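\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sv}{\mathsf{v}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Mp}{\mathrm{Mp}_2}

\begin{document}

\title{On the Nearly Maximal Growth of Eigenfunctions and Their Fourier Coefficients on Product Manifolds}
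\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On an $n$-dimensional Riemannian product, geodesic beam techniques improve the universal bound $h^{\frac{1-n}{2}}$ for Laplace eigenfunctions by a power of $\log(1/h)$. We show that no power of $h$ can be gained. For every $n\ge4$ we construct smooth metrics on $\T^2$ and $S^{n-2}$ whose product has exact, $L^2$-normalized eigenfunctions of size $h^{\frac{1-n}{2}+o(1)}$ at a fixed point. It follows that the little-$o$ bound for generalized Fourier coefficients under non-recurrence, and Sogge's $L^q$ bounds for $q\ge\frac{2(n+1)}{n-1}$, admit no power improvement on products, even for individual eigenfunctions. The metric on the torus contains closed optical circuits which read the binary digits of the frequency of a wave and adjust their length accordingly.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

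Let $(M,g)$ be a smooth, closed Riemannian manifold of dimension $n$, and let $\phi_h$ satisfy
\begin{equation}\label{efcn}
(-h^2\Delta_g-1)\phi_h=0,\qquad \|\phi_h\|_{L^2(M)}=1 .
\end{equation}
Let $H\subset M$ be a closed submanifold of codimension $k$, and let $\psi_h$ be $L^2(H)$-normalized functions whose wavefront set $A$ is a compact subset of the open coball bundle of $H$. The generalized Fourier coefficients of $\phi_h$ obey
\begin{equation}\label{univ}
|\langle\phi_h,\psi_h\rangle_{L^2(H)}|=O(h^{\frac{1-k}{2}}).
\end{equation}
When $H$ is a point, this is H\"ormander's bound for $|\phi_h(x)|$.

The bound \eqref{univ} can be attained only if many geodesics leaving $H$ are recurrent. When recurrence is quantitatively rare one gains a power of $\log(1/h)$, which is the length of time for which the wave group can be followed. It is natural to suspect that this logarithm is an artifact and that a power of $h$ should be gained. Products are a basic test case, since they satisfy the dynamical hypotheses automatically. We show that for products the suspicion is wrong.

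\subsection{Summary of Existing Results}
The estimate \eqref{univ} is due to H\"ormander \cite{Hor} for points, to Zelditch \cite{Zel} for $\psi_h$ constant, and to Brown \cite{Bro} in the form above. Let $\Sigma^A$ be the set of unit covectors over $H$ which project into $A$, and let $\mathcal R_A\subset\Sigma^A$ be its recurrent set. If $\psi_h$ has defect measure $\nu$, let $\nu^A$ be the lift of $\nu$ to $\Sigma^A$ which is uniform on the fibers. Extending work of Sogge--Toth--Zelditch \cite{STZ} and Canzani--Galkowski \cite{CG}, Brown \cite[Theorem 1.1]{Bro} proved
\begin{equation}\label{littleo}
\nu^A(\mathcal R_A)=0\quad\Longrightarrow\quad|\langle\phi_h,\psi_h\rangle_{L^2(H)}|=o(h^{\frac{1-k}{2}}).
\end{equation}

On every product of two manifolds of positive dimension, Canzani and Galkowski \cite{CGb} obtained
\begin{equation}\label{log}
\|\phi_h\|_{L^\infty}\le C h^{\frac{1-n}{2}}\big(\log (1/h)\big)^{-1/2},
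\end{equation}
matching B\'erard's bound in nonpositive curvature \cite{Ber}. They also gained a logarithm in the Weyl law on products \cite{CGw}. Power gains are known for special factors, such as round spheres and Zoll manifolds \cite{IW,HST,Wan}, and Iosevich and Wyman \cite[Conjecture 1.8]{IW} conjectured a power gain in the Weyl law on all products.

Most recently, Zhang \cite{Zha} found the sharp $L^2\to L^q$ bounds on products for spectral windows of logarithmic width. He records as open \cite[(1.13)]{Zha} whether, on every product and for each $q>2$, there are $\ep,\delta>0$ with
\begin{equation}\label{zhang}
\|\mathbf 1_{[\lambda,\lambda+\lambda^{-\ep}]}(\sqrt{-\Delta_g})\|_{L^2\to L^q}\le C\lambda^{\sigma(q)-\delta},
\end{equation}
where $\sigma(q)$ is Sogge's exponent \cite{Sog}. He notes that this would give the same power saving for individual eigenfunctions.

\subsection{Statement of Results}
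Our first theorem shows that \eqref{littleo} has no polynomial version on products. Throughout, $h\to0$ along a sequence.

\begin{theorem}\label{thm:four}
For every $k\ge4$ there are a closed Riemannian product $X$ of dimension $k$ and a point $z_0\in X$ with the following property. Let $H$ be any closed Riemannian manifold of positive dimension, regarded as the submanifold $\{z_0\}\times H$ of $M=X\times H$, and let $0\le c<1$. Then there are $\phi_h$ satisfying \eqref{efcn} and normalized eigenfunctions $\psi_h$ of $H$, with a defect measure $\nu$, such that $A\subset\{|\xi'|=c\}$, $\nu^A(\mathcal R_A)=0$, and
\[
|\langle\phi_h,\psi_h\rangle_{L^2(H)}|=h^{\frac{1-k}{2}+o(1)} .
\]
\end{theorem}

It is a consequence of our main result.

\begin{theorem}\label{thm:main}
For every $n\ge4$ there are $C^\infty$ metrics on $\T^2$ and $S^{n-2}$, a point $z_0$ of the Riemannian product $\T^2\times S^{n-2}$, and eigenfunctions of this product satisfying \eqref{efcn} with
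\[
|\phi_h(z_0)|=h^{\frac{1-n}{2}+o(1)} .
\]
\end{theorem}

We do not quantify the $o(1)$, and we do not treat $n=3$. Neither factor is nonpositively curved, so the theorem has no bearing on the conjectures in negative curvature.

A tensor product of two eigenfunctions is $O(h^{\frac{2-n}{2}})$. To prove Theorem \ref{thm:main} we therefore need $h^{-1+o(1)}$ pairs of eigenvalues with \emph{exactly} the same sum, all belonging to eigenfunctions of nearly maximal size. The zonal frequencies of a sphere are close to an arithmetic progression, so those of the torus must lie near the numbers $\sqrt{R^2-l^2}$, $l\in\Z$. Such sets appear in \cite[Proposition 1.6]{IW} as abstract examples.

A closed beam of fixed length resonates only along an arithmetic progression. We build a beam which is repeatedly split and recombined, so that interference selects a route whose length is a prescribed function of the frequency. This produces quasimodes. Two further perturbations turn them into eigenfunctions and make the sums of eigenvalues exact.

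Several ideas are borrowed. The beam carries the comb states of Gottesman, Kitaev and Preskill \cite{GKP}, reads its frequency digit by digit as in Kitaev's phase estimation \cite{Kit}, and computes by Barrington's theorem \cite{Bar}. Computation by smooth dynamics goes back to Moore \cite{Moo}. Composing weak kicks along a long passage near a separatrix is in the spirit of \cite{GTS}, and Lemma \ref{lem:chain} is a quantum analogue of the control of jets of Poincar\'e maps in \cite{KT}.

\subsection{Examples}

\begin{example}[$L^q$ norms]
Let $q\ge\frac{2(n+1)}{n-1}$, so that $\sigma(q)=\frac{n-1}2-\frac nq$. By Bernstein's inequality $\|\phi_h\|_{L^\infty}\le Ch^{-n/q}\|\phi_h\|_{L^q}$, the eigenfunctions of Theorem \ref{thm:main} satisfy $\|\phi_h\|_{L^q}=h^{-\sigma(q)+o(1)}$. Thus \eqref{zhang} fails for all these $q$, however narrow the window. We make no claim for smaller $q$.
\end{example}

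\begin{example}[A logarithm is available]
In Theorem \ref{thm:four}, the function $z\mapsto\langle\phi_h(z,\cdot),\psi_h\rangle_{L^2(H)}$ is an eigenfunction of $X$ of norm at most one. By \eqref{log}, the coefficients are $O(h^{\frac{1-k}{2}}(\log (1/h))^{-1/2})$. In this setting \eqref{littleo} can therefore be improved by a logarithm but not by a power.
\end{example}

\subsection{Organization of the paper}
Section \ref{sec:main} deduces Theorem \ref{thm:main} from the quasimode construction stated as Proposition \ref{prop}. Section \ref{sec:model} builds the circuit in a one-dimensional model. Section \ref{sec:metric} realizes it by a metric and proves Proposition \ref{prop}. Theorem \ref{thm:four} is proved in Section \ref{sec:rec}.

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

\subsection{Preliminaries}
Let $\T=\R^2/(10\Z\times2\pi\Z)$, with coordinates $(x,y)$, and let $\Delta=\partial_x^2+\partial_y^2$. For the metric $\rho\,(dx^2+dy^2)$, the eigenvalues $0=E_0<E_1(\rho)\le E_2(\rho)\le\cdots$ and real eigenfunctions $e_i$ satisfy $-\Delta e_i=E_i\rho e_i$ and $\int e_i^2\rho=1$.

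Fix a smooth $10$-periodic function $\rho_0(x)$ which equals $2$ on $[-3,3]$, equals $1+(x-5)^2$ near $x=5$, and exceeds $1$ elsewhere. Call $\rho>0$ \emph{admissible} if $\rho-\rho_0$ is smooth and compactly supported in $\{|x|<3\}\setminus\Gamma$, where $\Gamma=\{(x,x):|x|\le3\}$. Let $x_0=(0,0)$, and let $O$ be the disc of radius $1/10$ about $(0,\pi)$.

Put $d=n-2$. For $\sigma\in C_c^\infty((1,2))$ give $S^d$ the metric
\[
dr^2+a(r)^{4/(d-1)}g_{S^{d-1}},\qquad a=e^{\sigma}\sin^{(d-1)/2}r .
\]
Let $o$ be the pole $r=0$. The zonal eigenvalues $F_0<F_1(\sigma)<\cdots$ are simple. If $Z_l$ are the normalized zonal eigenfunctions, then $aZ_l$ is an eigenfunction of $-\partial_r^2+a''/a$. Near the poles $Z_l$ is a multiple of a Gegenbauer function. Matching its asymptotics with the WKB expansion in the interior (see \cite[Chapters 10 and 12]{Olv}) gives the following standard facts.
\begin{itemize}
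\item[(Z1)] $F_l$ has a complete asymptotic expansion $l^2+c_{-1}l+c_0+c_1l^{-1}+\cdots$.
\item[(Z2)] $Z_l(o)^2\asymp l^{d-1}$ for large $l$, uniformly for $\sigma$ bounded in $C^2$.
\item[(Z3)] On $[1,2]$, $aZ_l=\re(A_le^{i\sqrt{F_l}\,r})$ up to $O_{C^\infty}(l^{-\infty})$, with $A_l$ bounded in $C^\infty$ and $|A_l|\asymp1$.
\end{itemize}

The following proposition is proved in Section \ref{sec:metric}.

\begin{proposition}\label{prop}
Let $\rho$ be admissible, $\sigma\in C_c^\infty((1,2))$, $\kappa\ge1$, $K\ge30$ and $0<\ep<1/2$. There is $\ep'>0$ such that, along a sequence $\Lambda\to\infty$, there are an admissible $\rho_1$ with $\|\rho_1-\rho\|_{C^\kappa}\to0$, a real $V\in C^\infty(\T)$, and a set $\cL\subset\Z\cap[\Lambda/2,2\Lambda]$ with the following properties.
\begin{enumerate}
\item $\#\cL\ge\Lambda^{1-\ep}$, and $\cL$ is $\Lambda^{\ep'}$-separated.
\item $|\partial^jV|\le C_j\Lambda^{|j|}$ for all $j$, and $V$ is supported in a disc of radius $\Lambda^{\ep-1}$. The concentric disc of twice that radius lies in $\{|x|<3\}\setminus(\Gamma\cup O)$, and $\rho_1=2$ on it.
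\item For each $l\in\cL$ there is a smooth function $\omega_l$ on $[0,\Lambda^{-2K}]$ with
\[
\omega_l'(t)\le-1,\qquad|\omega_l(t)+F_l(\sigma)-2\Lambda^2|\le\Lambda^{-K}.
\]
For each such $l$ and $t$ there is $u\in C^\infty(\T)$ with $\|u\|_{L^2}\le1$, $|u(x_0)|^2\ge\Lambda^{1-\ep}$, and
\[
\|(\Delta+\omega_l(t)(\rho_1+tV))u\|_{L^2}+\Lambda^2\|u\|_{L^2(O)}\le\Lambda^{10-4K}.
\]
\end{enumerate}
\end{proposition}

A priori, each $u$ could be spread over very many eigenfunctions. The role of $V$ is to prevent this: it moves the energy of $u$, while having essentially low rank.

\begin{lemma}\label{lem:single}
In Proposition \ref{prop}, let $\rho_2=\rho_1$ outside $O$, with $\rho_2\to\rho$ uniformly as $\Lambda\to\infty$. For large $\Lambda$ there is $t\in[0,\Lambda^{-2K}]$ such that the following holds for every $\rho'$ sufficiently close to $\rho_2+tV$. For each $l\in\cL$ there is an index $i$ with
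\[
|E_i(\rho')+F_l-2\Lambda^2|\le2\Lambda^{-K},\qquad e_i(x_0)^2\ge\Lambda^{1-6\ep}.
\]
\end{lemma}

\begin{proof}
The metric $\rho_2$ has $O(\Lambda^2)$ eigenvalues below $3\Lambda^2$. Since $\omega_l'\le-1$, the set of $t$ for which some $\omega_l(t)$ is within $\Lambda^{1-3K}$ of one of them has measure $O(\Lambda^{4-3K})$. Fix $t$ outside this set. Fix $l$ and put $\omega=\omega_l(t)$.

Let $\mathcal V$ be the span of the eigenfunctions of $\rho_2+tV$ with $|E_i-\omega|\le\Lambda^{-3K}$. We claim that $\dim\mathcal V\le C\Lambda^{4\ep}$. Elliptic estimates at scale $1/\Lambda$ give $|\partial^jf|\le C_j\Lambda^{|j|+2}\|f\|$ near $\supp V$ for $f\in\mathcal V$. Take a $\Lambda^{-1-\ep}$-net of the disc containing $\supp V$; it has $O(\Lambda^{4\ep})$ points. If $f$ vanishes to a large fixed order at these points, Taylor's formula gives $|f|\le\Lambda^{-3K}\|f\|$ on $\supp V$. Then $\|(\Delta+\omega\rho_2)f\|\le C\Lambda^{-3K}\|f\|$, which forces $f=0$ by the choice of $t$. This proves the claim.

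For $\rho'$ close to $\rho_2+tV$, the number of eigenvalues in the closed window $|E-\omega|\le\Lambda^{-3K}$ does not increase, and $\|(\Delta+\omega\rho')u\|\le C\Lambda^{10-4K}$. Let $\Pi$ be the spectral projector onto this window. Then $\|(1-\Pi)u\|\le C\Lambda^{10-K}$, and so $\|(1-\Pi)u\|_{H^2}\le C\Lambda^{12-K}$. By Sobolev embedding, $|\Pi u(x_0)|^2\ge\frac12\Lambda^{1-\ep}$. By Cauchy--Schwarz, the sum of $e_i(x_0)^2$ over the window is at least $c\Lambda^{1-\ep}$, and it has $O(\Lambda^{4\ep})$ terms.
\end{proof}

The next lemma will let us undo the effect of a new circuit on finitely many old eigenvalues. It is a local form of genericity results in \cite{Uhl,PS}.

\begin{lemma}\label{lem:generic}
Given $\rho$ and $I$, there are arbitrarily small perturbations of $\rho$ in $C_c^\infty(O)$ for which $E_1,\dots,E_I$ are simple and $e_1^2,\dots,e_I^2$ are linearly independent on $O$.
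\end{lemma}

\begin{proof}
By unique continuation, no product of two eigenfunctions vanishes on all of $O$. Any multiple eigenvalue is therefore split at first order by some perturbation in $C_c^\infty(O)$, and we may assume simplicity.

Among nearby perturbations choose one maximizing the rank of $(e_i^2|_O)_{i\le I}$. The rank is then locally constant, so a relation $\sum c_ie_i^2=0$ on $O$ extends smoothly along $\rho+t\varphi$ for each $\varphi\in C_c^\infty(O)$. Modulo a fixed finite-dimensional space, $\dot e_i=E_iR_i(\varphi e_i)$, where $R_i$ is a generalized inverse of $-\Delta-E_i\rho$. Differentiating the relation shows that $\varphi\mapsto\sum c_iE_ie_iR_i(e_i\varphi)|_O$ has finite rank. Its principal symbol $|\xi|^{-2}\sum c_iE_ie_i^2$ must therefore vanish on $O$.

The space of relations is thus invariant under $(c_i)\mapsto(E_ic_i)$. Since the $E_i$ are distinct, it is zero or contains a coordinate vector. The latter contradicts unique continuation.
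\end{proof}

The exact coincidences are arranged on the sphere.

\begin{lemma}\label{lem:tune}
Let $\cL_0$ be a finite set for which the differentials $dF_l$, $l\in\cL_0$, are independent at $\sigma$. Let $\cL\subset\Z\cap[\Lambda/2,2\Lambda]$ be $\Lambda^{\ep'}$-separated, and let $K\ge30$. If $\Lambda$ is large and $|\eta_l|\le2\Lambda^{-K}$, there is $\sigma'\in C_c^\infty((1,2))$ with
\[
F_l(\sigma')=F_l(\sigma)+\eta_l\quad(l\in\cL_0\cup\cL),\qquad\|\sigma'-\sigma\|_{C^\kappa}\le C_\kappa\Lambda^{\kappa+1-K},
\]
at which the differentials $dF_l$, $l\in\cL_0\cup\cL$, are independent.
\end{lemma}

\begin{proof}
The Rayleigh quotient gives $dF_l(\varphi)=2|S^{d-1}|\int\varphi\,(Z_l'^2-F_lZ_l^2)a^2dr$. For $l\in\cL_0$ fix functions $\varphi_l$ dual to these differentials. For $l\in\cL$ put $\varphi_l=\chi\re(A_l^2e^{2i\sqrt{F_l}r})$, where $0\le\chi\in C_c^\infty((1,2))$ is fixed and nonzero.

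By (Z3), $-dF_l(\varphi_l)\asymp\Lambda^2$ for $l\in\cL$. Integration by parts gives $dF_{l'}(\varphi_l)=O(\Lambda^{-\infty})$ for $l\in\cL$ and all other $l'\in\cL_0\cup\cL$. The entries with $l\in\cL_0$, $l'\in\cL$ are $O(\Lambda^2)$. So the Jacobian at $0$ of $c\mapsto(F_l(\sigma+\sum c_{l'}\varphi_{l'}))_l$ has a bounded inverse in $\ell^\infty$.

The potential $a''/a$ changes by $O(\Lambda^3|c|_\infty)$, and the gaps of $(F_l)$ are bounded below. Hence the map is holomorphic for $|c|_\infty<\Lambda^{-4}$, with bounded variation there. By Cauchy's estimate its second derivative is $O(\Lambda^8)$ on half of that ball. The inverse function theorem gives a solution with $|c|_\infty=O(\Lambda^{-K})$, at which the Jacobian is still invertible.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
We construct admissible $\rho^{(j)}$, functions $\sigma^{(j)}$, numbers $R_j\to\infty$, and finite sets $\mathcal B_j$ of pairs $(i,l)$, with no $i$ or $l$ used twice. At stage $j$ we require, for all $j'\le j$,
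\begin{equation}\label{blocks}
E_i+F_l=R_{j'}^2\quad\text{for }(i,l)\in\mathcal B_{j'},\qquad\sum_{(i,l)\in\mathcal B_{j'}}e_i(x_0)^2Z_l(o)^2>R_{j'}^{\,n-1-1/j'}.
\end{equation}
We also require that the $E_i$ used so far are simple, that their $e_i^2$ are independent on $O$, and that the $dF_l$ used so far are independent. Start from $\rho_0$ and $\sigma=0$.

Given stage $j-1$, apply Proposition \ref{prop} with $\kappa=j+2$, $K=\kappa+30$ and $\ep=1/(10j)$. Then proceed in three steps.

\emph{Restoring the old eigenvalues.} We have $dE_i(\varphi)=-E_i\int\varphi e_i^2$, so the old $dE_i$ are independent on $C_c^\infty(O)$. By the implicit function theorem, we can add to $\rho_1$ an element of a fixed finite-dimensional subspace of $C_c^\infty(O)$, tending to $0$ as $\Lambda\to\infty$, which returns the old $E_i$ to their previous values. Call the result $\rho_2$.

\emph{Choosing eigenfunctions.} Take $t$ from Lemma \ref{lem:single}. Let $\rho^{(j)}$ be a very small perturbation of $\rho_2+tV$ given by Lemma \ref{lem:generic}, with $I$ large enough to cover all eigenvalues below $3\Lambda^2$. Let $\mathcal B_j$ consist of the pairs $(i,l)$, one for each $l\in\cL$, from Lemma \ref{lem:single}, and put $R_j^2=2\Lambda^2$. The old $E_i$ have moved by $O(\Lambda^{-2K})$. Thus all the equalities in \eqref{blocks} hold up to $2\Lambda^{-K}$.

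\emph{Tuning the sphere.} Lemma \ref{lem:tune} gives $\sigma^{(j)}$ for which these equalities are exact. By (Z2), the new sum in \eqref{blocks} is at least $c\Lambda^{1-\ep}\Lambda^{1-6\ep}\Lambda^{d-1}=c\Lambda^{n-1-7\ep}$. This exceeds $R_j^{n-1-1/j}$ for large $\Lambda$.

As $\Lambda\to\infty$, the changes in $\rho$ and $\sigma$ tend to $0$ in $C^{j+2}$. Simplicity and the strict inequalities in \eqref{blocks} are open conditions in $C^2$. Choosing each $\Lambda$ large enough, we obtain $C^\infty$ limits $\rho>0$ and $\sigma$ which satisfy all of these conditions. The equalities pass to the limit by continuity. On the limiting product,
\[
\sum_{(i,l)\in\mathcal B_j}e_i(x_0)Z_l(o)\;e_i\otimes Z_l
\]
is an eigenfunction with eigenvalue $R_j^2$. After normalization, its square at $z_0=(x_0,o)$ is the sum in \eqref{blocks}. Together with H\"ormander's upper bound, this proves the theorem with $h=1/R_j$. \hfill$\square$

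\section{Reading the Frequency}\label{sec:model}

Fix the data of Proposition \ref{prop} and $0<\delta<\ep/(200\kappa)$. Let $N$ be a large power of $2$, and put
\[
B=N^\delta,\qquad\beta=B^{-6},\qquad\mu\in[N,N+NB^{-5}],\qquad\hbar=1/\mu .
\]
Constants may depend on the fixed data but not on $N$ or $\mu$. A function is \emph{negligible} if its Schwartz seminorms are $O(N^{-\infty})$.

We work in $L^2(\R_q)$, with $p=\hbar D_q$ and the Weyl quantization $\Op$. A function $f$ with polynomially bounded Schwartz seminorms is \emph{confined} to a rectangle if $\Op(a)f$ is negligible whenever $a$ vanishes on the rectangle and $|\partial^ja|\le C_jB^{20|j|}$. Since $B^{20}\ll\hbar^{-1/4}$, the symbol calculus and Egorov's theorem apply \cite[Chapters 4 and 11]{Zwo}. In particular, confinement is transported by the classical flow over bounded times.

We allow two kinds of gates.
\begin{itemize}
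\item A \emph{linear gate} is one of five metaplectic operators: the identity, the dilation $f\mapsto\sqrt2f(2q)$ and its inverse, and the $\hbar$-Fourier transform (with a metaplectic choice of phase) and its inverse.
\item A \emph{kick} is specified by at most $30B^2$ intervals $I_i\subset[-\beta,\beta]$ at mutual distances at least $B^{-11}$, and by numbers $|s_i|,|t_i|\le1/B$, all independent of $\mu$. It acts on a sum $\sum f_i$, with $f_i$ confined to $I_i\times[-\beta,\beta]$, and gives $\sum e^{i\mu(s_i+t_iq)}f_i$.
\end{itemize}

Let $\cc$ be the least power of $2$ with $\cc\ge B^4$, and let $J$ be the largest integer with $\cc2^J\le NB^{-5}$. Call an integer $0\le m<2^J$ \emph{good} if
\[
\dist\big((m+\vartheta)2^{-j},\Z\big)\ge6/B\qquad\text{for all }0\le j<J,\ \ \vartheta\in[\tfrac14,\tfrac34].
\]
For each $j$ the proportion of $m$ failing this is $O(1/B)$, so at least half of all $m$ are good.

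Fix $\zeta\in C_c^\infty((-1,1))$ and a Schwartz function $v$ with $\hat v\in C_c^\infty((-1,1))$, such that $\zeta(0)=v(0)=1$. For $\theta\in\R/\Z$ and $r\in\{0,\dots,9\}$ define the comb state
\[
w_{\theta,r}(Y)=e^{i(\mu/N)B^3rY}\,v(Y/B)\sum_{j\in\Z}\zeta\big(B(Y-j-\theta)\big).
\]
Its $L^2$ norm is bounded. Write $w=w_{0,0}$; then $w(0)=1$ and $\|\hat w\|_{L^1}\le C$. Choose powers of two $k_1\asymp B^9$ and $k_2\asymp NB^{-9}$ with $20B^3/k_1\le\beta$ and $20B^3k_2/N\le\beta$, and put
\[
f_*(q)=k_2^{1/2}w(k_2q).
\]

We use Barrington's theorem \cite[Theorem 1]{Bar} in the following form. Suppose that a Boolean function of bits $m_0,\dots,m_{J-1}$ has a circuit of fan-in two and depth $D$. Then there is a list of at most $4^D$ instructions $(j,\pi_0,\pi_1)$, with $\pi_0,\pi_1$ permutations of $\{0,\dots,4\}$, such that the ordered product of the $\pi_{m_j}$ is the identity when the function is $0$ and is a fixed $5$-cycle when it is $1$.

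\begin{lemma}\label{lem:program}
Let $\gamma:\{0,\dots,2^J-1\}\to[0,1/B]$ take values with at most $C_0\log N$ binary places. Suppose that each binary digit of $\gamma(m)$ is computed from the bits of $m$ by a circuit of depth at most $C_0\log\log N$. Then there is a sequence of $(\log N)^{O(1)}$ gates which maps
\[
f_*\longmapsto e^{i\mu\gamma(m)}f_*
\]
up to negligible errors, whenever $m$ is good and $|\mu-N-\cc(m+\frac12)|\le\cc/4$. The intermediate states and their pieces $f_i$ have bounded norms and are confined to $[-\beta,\beta]^2$. The linear gates, and the places of the kicks in the sequence, depend only on $N,\delta,C_0$.
\end{lemma}

\begin{proof}
Put $P=(N/\mu)D_Y$. The state $w_{\theta,r}$ is supported within $1/B$ of $\theta+\Z$, and is negligible for $|Y|>B^2$. Expand the periodic factor in a Fourier series. The modes with $|j|>B^2$ are negligible. For $|j|\le B^2$, the $j$th mode has $P$-spectrum within $2/B$ of $B^3r+2\pi j$, because $\mu/N=1+O(B^{-5})$. Consequently the following operations are exact up to negligible errors. Each uses operators $e^{i\mu a(Y)}$ or $e^{i\mu a(P)}$, with $a$ piecewise affine and independent of $\mu$.

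\emph{Rotation.} For $|\tau|\le B^{-4}$, let $a(P)=-2\pi j\tau$ on $|P-B^3r-2\pi j|\le1$, for $|j|\le B^2$ and all $r$. This maps $w_{\theta,r}$ to $w_{\theta+\mu\tau,r}$.

\emph{Conditional shift.} For $|j|\le B^2$, let $a(Y)=0$ on $[j+\frac1B,j+\frac12-\frac1B]$ and $a(Y)=\pm5B^3Y/N$ on $[j+\frac12+\frac1B,j+1-\frac1B]$. Suppose $\dist(\theta,\frac12\Z)\ge3/B$. Then $w_{\theta,r}$ is unchanged if $\theta\in(0,\frac12)$, and becomes $w_{\theta,r\pm5}$ if $\theta\in(\frac12,1)$.

\emph{Permutation.} Let $\pi$ permute $\{0,\dots,9\}$, and let $J_r$ be the interval of radius $B^3/4$ about $B^3r$. Apply in turn
\[
a(P)=-\frac{B^3rP}{N}\ \text{ on }J_r,\qquad a(Y)=\frac{B^3(\pi(r)-r)(Y-B^3r)}{N}\ \text{ on }J_r,\qquad a(P)=\frac{B^3rP}{N}\ \text{ on }J_{\pi(r)}.
\]
The state $w_{\theta,r}$ becomes $w_{\theta,r}(Y-B^3r)$, then $w_{\theta,\pi(r)}(Y-B^3r)$, and finally $w_{\theta,\pi(r)}$.

\emph{Phase.} Taking $a(P)=s_r$ on $J_r$ multiplies $w_{\theta,r}$ by $e^{i\mu s_r}$.

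To execute an instruction $(j,\pi_0,\pi_1)$ on $w_{0,r}$ with $r\le4$, first rotate with $\tau=1/(\cc2^{j+1})$. Write $\mu=N+\cc(m+\vartheta)$. Since $N\tau\in\Z$, we get $\theta=(m+\vartheta)2^{-j-1}$ modulo $1$. As $m$ is good, $\dist(\theta,\frac12\Z)\ge3/B$, and $\theta\in(\frac12,1)$ exactly when $m_j=1$. Now shift conditionally by $+5$, permute the first five values by $\pi_0$ and the last five by $\pi_1$, shift conditionally by $-5$, and rotate back. The result is $w_{0,\pi_{m_j}(r)}$.

For each binary place $2^{-i}\le1/B$ of $\gamma$, run its Barrington program, apply the phase with $s_0=0$ and $s_r=2^{-i}$ for $r\ne0$, and run the inverse program. Altogether this maps $w$ to $e^{i\mu\gamma(m)}w$. Pad all programs to the same length with trivial instructions.

It remains to convert these operations to gates. Represent $F(Y)$ by $k^{1/2}F(kq)$. For $k=k_1$, each $e^{i\mu a(Y)}$ above is a kick. For $k=k_2$ we have $p=k_2P/N$, so each $e^{i\mu a(P)}$ is a kick conjugated by the Fourier transform. Indeed, the intervals lie in $[-10B^3,10B^3]$, and after rescaling their gaps are at least $cB^{-10}$. The constants and slopes are at most $1/B$. We pass between $k_1$ and $k_2$ by $O(\log N)$ dilations, and the states are confined to $[-\beta,\beta]^2$ for all $k_1\le k\le k_2$.
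\end{proof}

\section{Realizing the Gates: Proof of Proposition \ref{prop}}\label{sec:metric}

Our waves cross the flat strip $|x|\le3$ close to $\Gamma$. They then wind many times around the neck $x=5$ and return to the strip. Weak lenses placed in the strip will steer them. Fix an integer $W$, to be taken large in terms of $K$ and $\delta$.

\subsection{One lap}
As $\eta\uparrow1$, we have $\int_0^{10}\eta(\rho_0-\eta^2)^{-1/2}dx=\log\frac1{1-\eta}+O(1)$. So we can choose $\alpha\asymp B^{-20\kappa}$ such that at $\eta=1-\alpha$ this integral is $2\pi n_0$, with $n_0\in\Z$. Put
\[
\Lambda=N/\alpha,\qquad\lambda=\mu/\alpha,\qquad q=y-x,\qquad\eta=1+\alpha p,\qquad\xi=\sqrt{2-\eta^2}.
\]
Our states will be confined to an $o(1)$-neighborhood of $(q,p)=(0,-1)$. We tacitly cut off symbols, and Fourier transforms, outside a fixed neighborhood of that point. A state $f$ determines the solution
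\[
\cE f(x,y)=\frac{\mu}{2\pi}\int\xi^{-1/2}e^{i\lambda(\xi x+\eta y)}\hat f(\mu p)\,dp
\]
of $(\Delta+2\lambda^2)u=0$.

A \emph{Hamiltonian} will mean a piecewise smooth path of finite sums $a(t)=\sum_j\hbar^{2j}a_j(t,q,p)$, with $a_j$ real, independent of $\hbar$, and bounded with all derivatives. Its propagator solves $\hbar D_tU=\Op(a(t))U$, $U(0)=I$. It is essential that only even powers of $\hbar$ occur.

Fix $\chi\in C_c^\infty((1,2))$ with integral $1$. A \emph{lens} is a real polynomial $\sv(q)$ of degree at most $W$ with bounded coefficients.

\begin{lemma}\label{lem:lap}
There is a number $L$, with $1\le L\le C\log\Lambda$, and there are operators $\sT$ and $\sL_\sv$ with the following properties.
\begin{enumerate}
\item $\sT=e^{i\mu T(p)}$ for a Hamiltonian $T=\sum\hbar^{2j}T_j(p)$ with $T_0(-1)=T_0'(-1)=0$ and $T_0''(-1)=-1+o(1)$.
\item $\sL_\sv$ is the propagator of a Hamiltonian which differs by $O(\alpha)$, smoothly in the coefficients of $\sv$, from a Hamiltonian generating $e^{i\mu\sv(q)}$. Moreover, $\sL_0=I$.
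\item For each state $f$ of bounded norm there is $u$ on $[-2,9]\times\R$ with $u=\cE f$ for $x\le1/2$,
\[
u(x+10,y+2\pi n_0)=e^{i\lambda L}\,\cE(\sT\sL_\sv f)(x,y)\qquad(-3\le x\le-1),
\]
and
\[
\|\langle y\rangle u\|\le\alpha^{-1/2},\qquad\big\|\langle y\rangle\big(\Delta+\lambda^2(\rho_0+2\alpha\chi(x)\sv(q))\big)u\big\|\le\Lambda^3\alpha^W .
\]
If $f$ is confined to $I\times I'$, then $u$ is negligible on $\{x\le3,\ \dist(q,I)\ge B^{-12}\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{The neck.} Let $Q=\rho_0-\eta^2$. Solve $\Xi^2=Q+\lambda^{-2}\Xi^{1/2}\partial_x^2(\Xi^{-1/2})$ by a series $\Xi=\sum\lambda^{-2j}\Xi_j$ with $\Xi_0=\sqrt Q$, truncated at $j=W$. Then $\Xi^{-1/2}\exp(i\lambda\int_0^x\Xi+i\lambda\eta y)$ is the WKB solution for $\rho_0$, and $\Xi=\xi$ in the flat strip.

Put $\varrho^2=\alpha+(x-5)^2$. For $0\le x\le10$ and $p$ near $-1$ we have $Q\asymp\varrho^2$ and $\partial_x^iQ=O(\varrho^{2-i})$, while the $p$-derivatives of $Q$ are $O(\alpha)$ and independent of $x$. By induction, $\Xi_j=O(\varrho^{1-4j})$ together with its $p$-derivatives. Thus the relative error in the equation is $O(\lambda^2\hbar^{2W})$.

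Define $L$ and $T$ by
\[
\lambda\Big(\int_0^{10}\Xi\,dx+2\pi n_0\eta\Big)=\lambda L+\mu T(p),\qquad T_0(-1)=0.
\]
Then $L\asymp\log(1/\alpha)$. For $j\ge1$, $T_j=\alpha^{2j-1}\int\Xi_j$ is bounded with its derivatives. The choice of $\alpha$ gives $T_0'(-1)=0$. Finally, $T_0''=-\alpha\int\rho_0Q^{-3/2}dx$ is bounded with its derivatives and tends to $1/p$.

\emph{The lens.} For $|x|\le3$ substitute $u=e^{i\lambda(x+y)}\tilde u(x,q)$. The equation becomes
\[
\Big(\hbar D_x-\chi\sv+\frac\alpha2\big((\hbar D_x-p)^2+p^2\big)\Big)\tilde u=0 .
\]
It follows from $\hbar D_x\tilde u=R\tilde u$ provided that
\[
R-\chi\sv+\frac\alpha2\big(R^2+(\hbar D_xR)-2pR+2p^2\big)=0 .
\]
This has a unique solution as a formal power series in $\alpha$, whose coefficients are differential operators in $q$. Put $F=1+\alpha(\frac12(R+R^*)-p)$. Subtracting the adjoint of the last equation from it gives $(\hbar D_xF)+FR-R^*F=0$. Hence
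\[
\mathsf H=F^{1/2}RF^{-1/2}+(\hbar D_xF^{1/2})F^{-1/2}=\chi\sv+O(\alpha)
\]
is formally self-adjoint, and $F^{1/2}\tilde u$ evolves by $\mathsf H$.

The Weyl symbols which are polynomials in $\hbar/i$ with real coefficients are closed under products, adjoints and $\hbar D_x$. The coefficients of $\mathsf H$ belong to this class. Being self-adjoint, they are even in $\hbar$.

Truncate the series at order $\alpha^W$. Let $U_\sv(x)$ be the propagator of $\mathsf H$, and put $\sL_\sv=U_0(3)^{-1}U_\sv(3)$. Outside $\supp\chi$, $F$ and $\mathsf H$ are the truncated expansions of $\xi$ and $(\xi-1)/\alpha+p$. So the approximate solution $\tilde u=F^{-1/2}U_\sv(x)f$ agrees with $\cE f$ before the lens and with $\cE\sL_\sv f$ after it, up to a relative error $O(\mu\alpha^{W+1})$.

Glue with cutoffs in $x$, and continue $\cE\sL_\sv f$ through the neck with the WKB solutions. Their amplitude is $O(\alpha^{-1/4})$ and their displacement in $y$ is $O(\log\Lambda)$, which gives the bounds in (3). The last assertion holds because the flow of $\mathsf H$ moves $q$ by $O(\alpha)$, and $\alpha\ll B^{-12}$.
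\end{proof}

\subsection{Removing the aberrations}
Neither $\sT$ nor $\sL_\sv$ is an exact gate, and the errors depend on $\lambda$. We now show that a bounded number of laps, with lenses independent of $\lambda$, can reproduce a gate to any prescribed order.

Give $q$ and $p$ weight $1$, and $\hbar$ weight $2$. Let $\mathfrak g$ be the space of real polynomials in $q,p,\hbar^2$ of weight at least $2$, modulo terms of weight greater than $W$, with the Moyal bracket $\frac i\hbar[\cdot,\cdot]$. The bracket of terms of weights $j$ and $j'$ has weight $j+j'-2$. Thus $\mathfrak g=\mathfrak{sl}_2\ltimes\mathfrak n$, where $\mathfrak n$ is nilpotent and consists of the weights at least $3$. Let $G=\Mp\ltimes\exp\mathfrak n$, where $\Mp$ is the metaplectic group, identified with its action on $L^2(\R)$.

For $z=(q_0,p_0)$ let $\tau_zf=e^{i\mu p_0(q-q_0)}f(q-q_0)$. Given a Hamiltonian $a$ and a point $z(0)$, let $z(t)$ solve $\dot q=-\partial_pa_0$, $\dot p=\partial_qa_0$. Then
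\[
U(t)\tau_{z(0)}=e^{i\mu s(t)}\tau_{z(t)}\tilde U(t),\qquad\dot s=a_0+p\dot q,\quad s(0)=0 .
\]
Here $\tilde U$ is generated by $\tilde a(t)$, which is $a(t,z(t)+\cdot)$ minus the affine Taylor polynomial of $a_0$. The jet of $\tilde a(t)$ lies in $\mathfrak g$. Define $g(t)\in G$ by $\dot gg^{-1}=\tilde a$ and $g(0)=1$. We call the final values of $z$, $s$ and $g$ the \emph{endpoint}, \emph{action} and \emph{holonomy}. They do not depend on $\hbar$.

\begin{lemma}\label{lem:jet}
Suppose that the holonomy $g$ lies in $\Mp$. If $f$ has bounded norm and is confined to $[-\beta,\beta]^2$, then at the final time $\tilde Uf=gf+O_{L^2}(\mu\beta^{W+1})$.
\end{lemma}

\begin{proof}
Write $g(t)=\mathsf m(t)\exp\mathsf n(t)$, with $\mathsf m\in\Mp$ and $\mathsf n\in\mathfrak n$. Regard $\mathsf n$ as a polynomial cut off outside a fixed ball. Put $X(t)=\frac i\hbar\Op(\mathsf n(t))$ and $U'=\mathsf me^X$. Then
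\[
\dot U'U'^{-1}=\dot{\mathsf m}\mathsf m^{-1}+\mathsf m\Big(\int_0^1e^{rX}\dot Xe^{-rX}dr\Big)\mathsf m^{-1}.
\]
Expand the integrand in $r$ to order $W$. Each commutator with $X$ raises the weight. The finite sum is the formula for $\dot gg^{-1}$ in $\mathfrak g$, so it equals $\frac i\hbar\Op(\tilde a)$ up to weight greater than $W$. The Taylor remainder also has weight greater than $W$, up to conjugation by $e^{rX}$.

All the flows involved fix the origin, so all states remain confined to a square of side $C\beta$. On such states a symbol of weight greater than $W$ acts with norm $O(\beta^{W+1})$, since $\hbar\le\beta^2$. Duhamel's formula gives $(\tilde U-U')f=O(\mu\beta^{W+1})$. At the final time $\mathsf n=0$.
\end{proof}

\begin{lemma}\label{lem:word}
Let $S=\exp(-p^2/2)\in G$. For each $g\in G$ there are $j\ge3$ and polynomials $v_1,\dots,v_{j-1}$ in the span of $q^2,\dots,q^W$ such that
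\[
g=Se^{v_{j-1}}S\cdots Se^{v_1}S,
\]
and the right side, as a function of the $v_i$, is a submersion to $G$ at this point.
\end{lemma}

\begin{proof}
The polynomials $(q+ip)^l$, where here $i\in\Z$ and $2\le l\le W$, generate $\mathfrak g$. Indeed, they span the $\hbar$-free part of $\mathfrak g$, so the algebra they generate is an $\mathfrak{sl}_2$-module. The part of $\mathfrak g$ of weight $l$ is $\bigoplus_r\hbar^{2r}\mathcal P_{l-4r}$, where $\mathcal P_e$ denotes the homogeneous polynomials of degree $e$. The summands are irreducible and pairwise non-isomorphic. Choose $l_1+l_2=l+2$ with $|l_1-l_2|\le1$. Then $l_1,l_2\ge2r+1$ whenever $l\ge4r$. So the Moyal bracket of $q^{l_1}$ and $p^{l_2}$ has a nonzero component $c\,\hbar^{2r}q^{l_1-2r-1}p^{l_2-2r-1}$ in every summand, and the claim follows.

The image of $Se^{-q^2/2}$ in $\mathrm{SL}_2$ has trace $1$, so $(Se^{-q^2/2})^{12}=1$ in $G$. The semigroup generated by $S$ and the $e^v$ is therefore a group. It contains the one-parameter subgroups $S^ie^{tq^l}S^{-i}$, whose generators generate $\mathfrak g$. Hence it is all of $G$.

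The span of the elements $\mathrm{Ad}_{g'}q^l$, $g'\in G$, is an ideal containing these generators, so it is $\mathfrak g$. Choose a basis $\mathrm{Ad}_{g_i}q^{l_i}$ from among them. The map $t\mapsto\big(\prod_ig_ie^{t_iq^{l_i}}g_i^{-1}\big)g$ is a submersion at $t=0$. Write each fixed factor as a word in $S$ and the $e^v$, and insert copies of $(Se^{-q^2/2})^{12}$ as needed so that the word begins and ends with $S$.
\end{proof}

\begin{lemma}\label{lem:chain}
For each linear gate $g$ there is an integer $j=j(g)\ge3$ with the following property. Let $q_0,\dots,q_j=O(B^{-2})$, $p_{\rm in},p_{\rm out}=-1+O(1/B)$, and $|s|\le1$. Define $p_i$ near $-1$ by $q_{i+1}-q_i=-T_0'(p_i)$, and put
\[
\sv_0=(p_0-p_{\rm in})(q-q_0),\qquad\sv_j=(p_{\rm out}-p_{j-1})(q-q_j).
\]
Then there are lenses $\sv_1,\dots,\sv_{j-1}$, independent of $\lambda$, such that
\[
\sL_{\sv_j}\sT\sL_{\sv_{j-1}}\sT\cdots\sT\sL_{\sv_0}\,\tau_{(q_0,p_{\rm in})}f=e^{i\mu s}\tau_{(q_j,p_{\rm out})}\,gf+O_{L^2}(\mu\beta^{W+1})
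\]
for all $f$ of bounded norm confined to $[-\beta,\beta]^2$. The state entering the $i$th lens is confined to $|q-q_i|\le C\beta$.
\end{lemma}

\begin{proof}
Write $\sv_i=\sum_lc_{il}(q-q_i)^l$ for $0<i<j$. By Lemma \ref{lem:jet}, it suffices to choose bounded $c_{il}$ for which the endpoint is $(q_j,p_{\rm out})$, the action is $s$, and the holonomy is $g$.

First replace each $\sL_\sv$ by $e^{i\mu\sv}$. Taking $c_{i1}=p_i-p_{i-1}$ makes the ray pass through all the $q_i$ and gives the right endpoint. The action is then fixed by $c_{j-1,0}$, the other $c_{i0}$ being zero. The holonomy is
\[
S_{j-1}e^{v_{j-1}}\cdots S_1e^{v_1}S_0,\qquad v_i=\sum_{l\ge2}c_{il}q^l,
\]
where $S_i$ is the exponential of the jet of $T$ at $p_i$, without the affine part of $T_0$.

Let $\delta_r$ be the automorphism of $G$ which multiplies terms of weight $l$ by $r^{l-2}$. It fixes $\Mp$ and preserves the class of the $v_i$. By Lemma \ref{lem:lap}(1), $\delta_rS_i$ is within $O(r)+o(1)$ of $S$. Fix $r$ small. By Lemma \ref{lem:word} and the implicit function theorem, the holonomy equation is solvable with $\delta_rS_i$ in place of $S_i$. Applying $\delta_r^{-1}$ solves the original equation with bounded $v_i$, at which the holonomy is a submersion in the $v_i$, uniformly in $N$.

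At this solution the endpoint and action do not vary with the $v_i$. Their derivative in $(c_{j-2,1},c_{j-1,1},c_{j-1,0})$ is uniformly invertible. To see this, note that the first two parameters change the ray leaving lens $j-1$ in independent directions, since $T_0''=-1+o(1)$, while the third changes only the action. So the map from $(c_{il})$ to endpoint, action and holonomy is uniformly a submersion, with bounded second derivatives.

By Lemma \ref{lem:lap}(2), restoring the true $\sL_\sv$ changes this map by $O(\alpha)$ in $C^1$. Hence there is an exact solution within $O(\alpha)$ of the one just found. Its ray passes within $O(\alpha)\ll\beta$ of each $q_i$, and Egorov's theorem gives the confinement.
\end{proof}

\subsection{A small phase shifter}
We now construct $V$. Let $G_0\in C_c^\infty(\R)$ be even and equal to $1$ near $0$. By Abel's formula, the radial function
\[
V_0(z)=-\frac1\pi\int_{|z|}^\infty\frac{G_0'(r)\,dr}{\sqrt{r^2-|z|^2}}\in C_c^\infty(\R^2)
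\]
has Radon transform $G_0$. Put $k_3=k_2/B^2$ and $\ell_1=1/(2\sqrt2k_3)$.

\begin{lemma}\label{lem:shift}
Let $z_1=(0,q_1)$, $V(z)=V_0(k_3(z-z_1))$, and $u=\cE\tau_{(q_1,p_1)}f_*$, where $p_1=-1+o(1)$. There is $u_1$ on $[-1,1]\times\R$, with $\|\langle y\rangle u_1\|\le\Lambda^3$, such that up to negligible errors
\[
(\Delta+2\lambda^2)u_1=-\lambda^2Vu,\qquad u_1=0\ \ (x\le-\tfrac12),\qquad u_1=i\lambda\ell_1u\ \ (x\ge\tfrac12),
\]
and $u_1$ is negligible for $|q-q_1|\ge\beta$.
\end{lemma}

\begin{proof}
Move $z_1$ to the origin. With $\lambda'=\sqrt2\lambda$ and $\mathbf e(\varphi)=(\cos\varphi,\sin\varphi)$, write $u=\int e^{i\lambda'z\cdot\mathbf e(\varphi)}A(\varphi)d\varphi$. The amplitude $A$ is supported within $O(\alpha)$ of $\pi/4$, and the definition of $w$ gives $|A^{(j)}|\le C_j\Lambda^2(\lambda B/k_2)^j$. The Fourier transform of $Vu$ is negligible outside an $o(\lambda)$-neighborhood of $(\lambda,\lambda)$.

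Let $\mathcal F_y$ be the Fourier transform in $y$, with dual variable $\zeta_2$, and let $\zeta_1=(\lambda'^2-\zeta_2^2)^{1/2}$. With a smooth cutoff to $|\zeta_2-\lambda|\le\lambda/10$, set
\[
\mathcal F_yu_1(x,\zeta_2)=-\lambda^2\int_{-\infty}^x\frac{\sin\zeta_1(x-x')}{\zeta_1}\,\mathcal F_y(Vu)(x',\zeta_2)\,dx' .
\]
This solves the equation, obeys the norm bound, and vanishes to the left of $\supp V$. To the right of $\supp V$ it equals $\frac{i\lambda^2}{2\zeta_1}e^{i\zeta_1x}\widehat{Vu}(\zeta_1,\zeta_2)$ up to a negligible error.

We have $\hat V(\zeta)=k_3^{-2}\hat G_0(|\zeta|/k_3)$. The function $\hat G_0$ has integral $2\pi$, and its higher moments vanish. Substituting $r=2\sin\frac{\varphi'-\varphi}2$ and expanding in $r$ gives
\[
\widehat{Vu}(\lambda'\mathbf e(\varphi))=\int\hat V\big(\lambda'(\mathbf e(\varphi)-\mathbf e(\varphi'))\big)A(\varphi')d\varphi'=\frac{2\pi}{k_3\lambda'}A(\varphi)+O(N^{-\infty}),
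\]
because $(k_3/\lambda)(\lambda B/k_2)=1/B$. The same holds for derivatives. As $d\zeta_2=\zeta_1d\varphi$, we get $u_1=i\lambda\ell_1u$ to the right of $\supp V$. For the remaining $x$, which are $O(1/k_3)$, the last assertion follows by integrating by parts in $\zeta_2$.
\end{proof}

\subsection{Proof of Proposition \ref{prop}}
\emph{Step 1: the program.} We will use the gates of Lemma \ref{lem:program}, adding two identity gates at the start, one at the end, and one between any two adjacent kicks. Assign $j(g)$ laps to a linear gate $g$, and $j(I)$ laps to a kick. Let $\ell$ be $L$ times the total number of laps. Then $1\le\ell\le(\log N)^{O(1)}$, and $\ell$ depends on $C_0$ but not on $\gamma$. We now define $\gamma$, with $C_0$ independent of $\ell$.

For $0\le m<2^J$ let $\tilde\lambda_m=(N+\cc(m+\frac12))/\alpha$. We compute in turn
\begin{itemize}
\item an integer $l_m=(2\Lambda^2-\tilde\lambda_m^2)^{1/2}+O(1)$;
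\item an approximation to $\lambda_m:=(2\Lambda^2-F_{l_m})^{1/2}=\tilde\lambda_m+O(1)$;
\item an integer $j_m$ with $\frac12<j_m-\ell\lambda_m/2\pi<3$;
\item a number $\gamma(m)=\alpha^{-1}(2\pi j_m/\lambda_m-\ell)+O(\Lambda^{-4K})$, which lies in $(0,C/N)$.
\end{itemize}
Both $\tilde\lambda_m/\Lambda$ and $l_m/\Lambda$ are $1+O(B^{-5})$. By (Z1), the square roots and the reciprocal may therefore be replaced by Taylor polynomials of bounded degree, with error $O(\Lambda^{-5K})$. So $\gamma(m)$ is obtained from $m$ and stored constants by a bounded number of additions, multiplications and truncations of numbers with $O(\log N)$ bits. These operations have circuits of depth $O(\log\log N)$ \cite[Chapter 3]{Weg}. Thus Lemma \ref{lem:program} applies, with $C_0$ uniform in $1\le\ell\le B$.

Let $\cL=\{l_m:m\text{ good}\}$. It has at least $c\Lambda\alpha B^{-9}$ elements and is $B$-separated, which gives (1). For $l=l_m$ and $0\le t\le\Lambda^{-2K}$, define
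\begin{equation}\label{resonance}
\lambda=\frac{2\pi j_m}{\ell+\alpha\gamma(m)+t\ell_1},\qquad\omega_l(t)=\lambda^2 .
\end{equation}
Since $c/\Lambda\le\ell_1\le1$ and $\ell\le B$, the conditions on $\omega_l$ in (3) hold. Also $\mu=\alpha\lambda$ is within $O(\alpha)$ of $N+\cc(m+\frac12)$.

\emph{Step 2: the metric.} Put $b=B^{-5}$, and define $p^\circ$ by $-T_0'(p^\circ)=b$. Arrange the gates in a cycle. To each junction between consecutive gates assign its own position in $4b\Z$. The junction before the first gate gets $q=0$, and the next gets $q=4b$. A state $f$ at the junction with position $q'$ is represented by $\tau_{(q',p^\circ)}f$. We join consecutive junctions by chains from Lemma \ref{lem:chain}.

For a linear gate, use one chain with $s=0$, $p_{\rm in}=p_{\rm out}=p^\circ$, $q_1=q_0+b$ and $q_{j-1}=q_j-b$. Its end lenses $\sv_0$ and $\sv_j$ vanish.

For a kick, use one chain for each interval $I_i$, with $g=I$, $s=s_i$, $p_{\rm in}=p^\circ$ and $p_{\rm out}=p^\circ+t_i$. This chain realizes $f_i\mapsto e^{i\mu(s_i+t_iq)}f_i$.

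Give all other lenses distinct unused positions in $4b\Z$. There are at most $B^3$ laps in all chains together, so every position can be taken $O(B^{-2})$. Multiply each interior lens by a cutoff equal to $1$ within $b/4$ of its position and supported within $b/3$. Multiply each end lens of the chain for $I_i$ by a cutoff equal to $1$ within $B^{-11}/4$ of the corresponding translate of $I_i$ and supported within $B^{-11}/3$. As no two kicks are adjacent, these cutoffs have disjoint supports. Let $\sv_*$ be the sum of all the lenses, cut off in this way, and put
\[
\rho_1=\rho+2\alpha\chi(x)\sv_*(y-x).
\]
Then $\|\rho_1-\rho\|_{C^\kappa}\le C\alpha B^{11\kappa}\to0$. There is no lens at $q=0$ or $q=4b$, so $\rho_1$ is admissible. For large $N$ the whole construction lies in the neighborhood of $\Gamma$ where $\rho=2$. Take $V$ from Lemma \ref{lem:shift} with $z_1=(0,4b)$. Since $k_3\asymp\Lambda\alpha B^{-11}$, property (2) holds.

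\emph{Step 3: the quasimodes.} Fix a good $m$, and take $t$ and $\lambda$ as in \eqref{resonance}. Lemma \ref{lem:program} gives an ideal state at each junction, starting from $f_*$. Feed each ideal state, or its pieces $f_i$, into the chains that follow. This assigns to each lap $e$ an incoming state $f_e$ and a lens $\sv_e$, possibly zero. At the last lens $\sv_j$ of a chain for a kick, we take the incoming state to be $\sL_{\sv_j}^{-1}$ applied to the ideal output of that chain. It is then confined near the correct translate of $I_i$.

Include in $f_e$ a factor $e^{i\lambda L}$ for each preceding lap. Include also a factor $e^{i\lambda t\ell_1}$ after the lap $e_1$ which starts at $q=4b$. The total factor around the cycle is $e^{i\lambda(\ell+\alpha\gamma(m)+t\ell_1)}$, which equals $1$ by \eqref{resonance}. By Lemma \ref{lem:chain},
\begin{equation}\label{closing}
\sum_ef_e=\sum_ec_e\,e^{i\lambda L}\,\sT\sL_{\sv_e}f_e+O_{L^2}(B^3\mu\beta^{W+1}),
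\end{equation}
where $c_{e_1}=e^{i\lambda t\ell_1}$ and $c_e=1$ otherwise.

Let $u_e$ be the solution of Lemma \ref{lem:lap}(3) for $f_e$ and $\sv_e$. By confinement, $u_e$ is negligible wherever $\rho_1+tV$ differs from the coefficient used to construct it, except that $u_{e_1}$ meets $V$. For that lap, let $u_1$ be the corrector of Lemma \ref{lem:shift}, multiplied by the phase factor in $f_{e_1}$. Use $u_{e_1}+tu_1$ for $x\le1/2$ and $c_{e_1}u_{e_1}$ for $x\ge1$, joined by a cutoff. This creates an error $O(\Lambda^9t^2)$.

Choose $\chi_1\in C_c^\infty((-2,9))$, equal to $1$ on $[-1,8]$, whose translates by $10\Z$ sum to $1$. Let $u$ be the periodization of $\chi_1(x)\sum_eu_e$ over $10\Z\times2\pi\Z$. The weight $\langle y\rangle$ in Lemma \ref{lem:lap} controls the $L^2$ norm of the periodization. Where the translates of $\chi_1$ overlap, $u$ interpolates between the periodizations of $\cE$ applied to the two sums in \eqref{closing}. Consequently
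\[
\|(\Delta+\lambda^2(\rho_1+tV))u\|\le C\Lambda^{4}(\alpha^W+\beta^W)+C\Lambda^9t^2 .
\]
For $W$ large, this is at most $\frac12\Lambda^{10-4K}$. Moreover, $u$ is negligible on $O$, and $\|u\|\le CB^3\alpha^{-1/2}\le\alpha^{-1}$.

Only the lap starting at $q=0$ contributes to $u(x_0)$, up to a negligible error. Since $\xi=1+O(\alpha)$, $w(0)=1$ and $\|\hat w\|_{L^1}\le C$, we have $|u(x_0)|=(1+o(1))k_2^{1/2}$. Thus $\alpha u$ has norm at most $1$, and
\[
|\alpha u(x_0)|^2\ge c\Lambda\alpha^3B^{-9}\ge\Lambda^{1-\ep}.
\]
This proves (3). \hfill$\square$

\section{Recurrence: Proof of Theorem \ref{thm:four}}\label{sec:rec}

Let $X=\T^2\times S^{k-2}$ and $z_0$ be given by Theorem \ref{thm:main}. Let $\Phi_j$ be the eigenfunctions constructed there, with eigenvalues $R_j^2$. By Weyl's law on $H$, we can choose normalized eigenfunctions $\psi_j$ of $H$, with eigenvalues $\varkappa_j^2$, such that $\varkappa_j/R_j\to c/\sqrt{1-c^2}$. Put
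\[
h^{-2}=R_j^2+\varkappa_j^2,\qquad\phi_h=\Phi_j\otimes\psi_j,\qquad\psi_h=\psi_j .
\]
Then \eqref{efcn} holds and $A\subset\{|\xi'|=c\}$. After passing to a subsequence, $\psi_h$ has a defect measure $\nu$. Since $h\asymp1/R_j$,
\[
|\langle\phi_h,\psi_h\rangle_{L^2(H)}|=|\Phi_j(z_0)|=h^{\frac{1-k}{2}+o(1)} .
\]

It remains to show that $\nu^A(\mathcal R_A)=0$. Each fiber of $\Sigma^A\to A$ is the sphere of radius $\sqrt{1-c^2}$ in $T^*_{z_0}X$, and $\nu^A$ is uniform on it. A recurrent covector projects to a geodesic of $X$ which returns to $z_0$. So it suffices to show that the looping directions at $z_0$ form a null set.

Write a direction as $(\mathbf e_1\cos\theta,\mathbf e_2\sin\theta)$, where $\mathbf e_1,\mathbf e_2$ are unit covectors of the two factors and $0<\theta<\pi/2$. The return times of the geodesic with initial direction $\mathbf e_i$ form a discrete set. The geodesic in $X$ loops only if $\tan\theta$ is a quotient of two such times. For fixed $\mathbf e_1,\mathbf e_2$ this leaves countably many $\theta$, and Fubini's theorem completes the proof. \hfill$\square$

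\end{document}
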